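\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\calC{\mathcal{C}}
\def\calE{\mathcal{E}}
\def\calM{\mathcal{M}}
\def\calR{\mathcal{R}}
\def\Ed{\mathcal{E}^\dagger}
\def\Et{\widetilde{\mathcal{E}}}
\def\Nt{\widetilde{N}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Quasi-unipotence without an overconvergent Frobenius structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $k$ be a perfect field of characteristic $p>0$. We prove that an
overconvergent connection over $k((t))$ is quasi-unipotent as soon as it is a
subquotient of a convergent $F$-isocrystal, and that this fails for
extensions of convergent $F$-isocrystals. We also prove that a convergent
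Frobenius structure on an overconvergent isocrystal, over $k((t))$ or over any
$k$-variety, is itself overconvergent.
\end{abstract}

The main theorem of Kedlaya's paper \cite{Ked01} is Crew's conjecture that an
$F$-isocrystal over $k((t))$ is quasi-unipotent when its connection and its
Frobenius structure are both overconvergent. Here we remove the assumption that
the Frobenius structure is overconvergent, and recover it as a conclusion.

Crew's conjecture has been extended in several ways. Andr\'e \cite{And},
Mebkhout \cite{Meb} and Kedlaya \cite{Ked04} proved it for modules over the full
Robba ring. For general coefficient fields and for families see \cite{KedFam},
and for recent related work see \cite{Bel}, \cite{DMY}, \cite{Du}. Kedlaya has
also shown, with no Frobenius structure at all, that a solvable connection
satisfies the Robba condition after a finite extension
\cite[Theorem~22.1.4]{KedBook}. To pass from there to quasi-unipotence one must
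know that the $p$-adic exponents are rational. The usual argument for this needs
a Frobenius structure which converges on an annulus, because that is where the
exponents are defined. The Frobenius structures considered here are not assumed
to converge on any annulus, and no rate of decay is imposed on their
coefficients.

One might hope to settle the matter by full faithfulness, a Frobenius structure
being a horizontal section of an overconvergent connection. However, the theorems
of de~Jong \cite{dJ98} and Kedlaya \cite{KedFF} require an overconvergent
Frobenius structure to begin with. Tsuzuki \cite{Tsu} conjectured that none is
needed, but Abe \cite{Abe} showed that this is false in general. We argue in the
opposite order: we first determine the exponents, and then use them to descend
horizontal sections.

To state the results, let $K$ be a complete discretely valued field of
characteristic $0$ whose residue field $k$ has characteristic $p$, and normalize
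the valuation by $v(p)=1$. For a series $x=\sum_{i\in\ZZ}x_it^i$ over $K$ and
$r\geq 0$, put $w_r(x)=\inf_i\{v(x_i)+ri\}$; for vectors and matrices take the
minimum over the entries. Let $\calE$ be the field of series with
$w_0(x)>-\infty$ and $v(x_i)\to\infty$ as $i\to-\infty$. Let $\calR$ be the Robba
ring, consisting of the series with $v(x_i)+ri\to\infty$ as $i\to\pm\infty$ for
all small $r>0$. Let $\Ed$ be the field of series lying in both. In \cite{Ked01},
the rings $\calE,\Ed,\calR$ correspond to $\Gamma[1/p]$,
$\Gamma_{\mathrm{con}}[1/p]$, $\Gamma_{\mathrm{an},\mathrm{con}}$.

Fix a power $q$ of $p$ and a Frobenius lift
$\sigma(\sum x_it^i)=\sum\sigma(x_i)\sigma(t)^i$. Here $\sigma$ acts on $K$ by an
isometric lift of the $q$-power map, and $\sigma(t)\in\Ed$ satisfies
$w_0(\sigma(t)-t^q)>0$. We call $\sigma$ \emph{standard} if $\sigma(t)=t^q$. A
\emph{$\nabla$-module} is a finite free module $M$ with an action of
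$\theta=t\frac{d}{dt}$ obeying the Leibniz rule, and a \emph{Frobenius structure}
is a horizontal isomorphism $\sigma^*M\to M$. We say that a $\nabla$-module over
$\calE$ is \emph{of Frobenius type} if it is a subquotient of a $\nabla$-module
admitting a Frobenius structure. This property is stable under subquotients,
duals, tensor products and $\sigma^*$.

If $k$ is perfect, a finite separable extension $L$ of $k((t))$ determines an
unramified extension $\Ed_L$ of $\Ed$. This is a ring of the same kind in a new
variable, and $\sigma$ and the derivation extend to it (see \cite{Mat},
\cite{Ked04}). Let $\calE_L=\calE\otimes_{\Ed}\Ed_L$ and $\calR_L$ be the
corresponding versions of $\calE$ and $\calR$. A $\nabla$-module over $\Ed$ is
\emph{quasi-unipotent} if over some $\calR_L$ it becomes a successive extension
of trivial $\nabla$-modules.

\begin{theorem} \label{thm:main}
Let $M$ be a $\nabla$-module over $\Ed$. Suppose that $M\otimes\calE$ admits a
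Frobenius structure, or more generally that it is of Frobenius type.
\begin{enumerate}
\item[(a)] If $k$ is perfect, then $M$ is quasi-unipotent.
\item[(b)] Every horizontal element of $M\otimes\calE$ lies in $M$.
\item[(c)] Every Frobenius structure on $M\otimes\calE$ comes from one on $M$.
\end{enumerate}
\end{theorem}

Parts (b) and (c) hold for all $k$. For imperfect $k$, part (a) applies after $K$
is replaced by the completion of its direct limit under $\sigma$. Part (b) has
the following global consequence.

\begin{theorem} \label{thm:global}
Let $k$ be perfect, let $X$ be a separated $k$-scheme of finite type, and let
$\calM$ be an overconvergent isocrystal on $X/K$, with associated convergent
isocrystal $\widehat{\calM}$.
\begin{enumerate}
\item[(a)] If $\widehat{\calM}$ is a subquotient of a convergent isocrystal
admitting a Frobenius structure, then $\calM$ and $\widehat{\calM}$ have the same
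horizontal sections.
\item[(b)] Every Frobenius structure on $\widehat{\calM}$ comes from one on
$\calM$.
\end{enumerate}
\end{theorem}

Thus in the semistable reduction theorem \cite{KedSS}, which is the
higher-dimensional form of Crew's conjecture, the Frobenius structure need only
be convergent.

Since quasi-unipotence is stable under extensions, it is natural to ask whether
in Theorem~\ref{thm:main} it is enough for the Jordan--H\"older constituents of
$M\otimes\calE$ to admit Frobenius structures. It is not, even when they are
trivial.

\begin{theorem} \label{thm:counter}
For every $p$ there is a $\nabla$-module $M$ of rank $2$ over $\Ed$, with
$K=\QQ_p$, such that $M\otimes\calE$ is an extension of $\calE$ by $\calE$, but
$M$ is not quasi-unipotent and has no nonzero horizontal element.
\end{theorem}

The proof of Theorem~\ref{thm:main} uses the operator $\Pi_m$ which averages over
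the substitutions $t\mapsto\zeta t$ with $\zeta^{q^m}=1$. Unlike the Frobenius
structure, it makes sense both over $\calE$ and, given the Robba condition, over
$\calR$. Over $\calE$ we construct vectors for which the determinant of the
averages has a large coefficient in nearly the lowest possible degree. Over
$\calR$, this locates the exponents modulo $q^m$ up to an error $o(q^m)$, which
is enough to make them rational. The operator $\Pi_m$ is a form of Dwork's
$\psi^m$. Our use of it over $\calE$ is indebted to de~Jong's study of the
highest slope over a perfect ring \cite{dJ98} and to Colmez's study of bounded
$\psi$-orbits \cite{Col}.

\section{Averaging over roots of unity}

This section collects the known facts about $p$-adic differential equations that
we use; the general reference is \cite{KedBook}.

Let $M$ be a $\nabla$-module with a chosen basis. Take $r=0$ if the base ring is
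$\calE$, take $r>0$ small if it is $\calR$, and allow both if it is $\Ed$. Let
$B_j$ be the matrix whose columns are the images of the basis vectors under
$\binom{\theta}{j}=\frac{t^j}{j!}(\frac{d}{dt})^j$, and put
\[
\rho_M(r)=\max\Big\{0,\ \limsup_{j\to\infty}\frac{-w_r(B_j)}{j}\Big\}.
\]
Then $p^{-\rho_M(r)}$ is the intrinsic generic radius of convergence; in
particular it is unaffected by a change of basis defined at $r$. We say that $M$
satisfies the \emph{Robba condition} if $\rho_M(r)=0$ for all small $r>0$. This
condition is preserved by adjoining $t^{1/l}$ with $l$ prime to $p$.

\begin{lemma} \label{lem:radius}
Let $M$ be a $\nabla$-module over $\Ed$.
\begin{enumerate}
\item[(a)] If $\rho_M(0)=0$, then $\rho_M(r)\to 0$ as $r\to 0^+$.
\item[(b)] If $w_r(B_1)$ can be made arbitrarily large by changes of basis
defined at $r$, then $\rho_M(r)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
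By the Leibniz rule, the operator $(\frac{d}{dt})^J$ raises $w_r$ by at least
$v(J!)-rJ+\min_{j\leq J}w_r(B_j)$. Taking its powers gives
\[
\rho_M(r)\leq\frac{1}{p-1}-\frac{v(J!)}{J}-\frac1J\min_{0\leq j\leq J}w_r(B_j)
\qquad (J\geq 1).
\]
Fix $J$. In (a), $w_r(B_j)\to w_0(B_j)$ as $r\to 0^+$. In (b), the minimum can be
made $0$, since for $j\geq1$ the matrix $B_j$ is a polynomial without constant
term in $B_1$ and its derivatives. In both cases we conclude by letting
$J\to\infty$.
\end{proof}

\begin{lemma} \label{lem:solv}
If $V$ is of Frobenius type, then $\rho_V(0)=0$. Moreover, being of Frobenius
type does not depend on the choice of $\sigma(t)$.
\end{lemma}
\begin{proof}
We recall the usual argument (compare \cite[\S\S17.2--17.3]{KedBook}). We may
assume $V\cong\sigma^*V$. Let $c$ be the least positive value of $v$ on $K$. If
$v(Z)=z>0$, then substituting $t(1+Z)$ for $t$ multiplies $\sigma(t)$ by $1+Z'$
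with $w_0(Z')\geq\min\{qz,z+c\}$. Hence
$\rho_{\sigma^*V}(0)\leq\max\{\rho_V(0)/q,\ \rho_V(0)-c\}$, which forces
$\rho_V(0)=0$. The Taylor series now converges and identifies the pullbacks of
$V$ along any two Frobenius lifts which agree on $K$.
\end{proof}

When $\rho_M(r)=0$, the series of operators
$(1+Z)^\theta=\sum_j\binom{\theta}{j}Z^j$ converges with respect to $w_r$ for
$v(Z)>0$. Taking $Z=\zeta-1$ and extending the constants, we get an action
$\zeta^\theta$ of the $p$-power roots of unity. It is semilinear for
$t\mapsto\zeta t$, and compatible with tensor products and horizontal maps. Put
\[
\Pi_m=q^{-m}\sum_{\zeta^{q^m}=1}\zeta^\theta.
\]
This operator is defined over $K$ and commutes with multiplication by $t^{q^m}$.
On the base ring, it retains the terms whose degree is divisible by $q^m$.
Semilinearity gives
\begin{equation} \label{eq:expand}
x=\sum_{b=0}^{q-1}t^{-b}\,\Pi_1(t^bx).
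\end{equation}
If $\sigma$ is standard and $V$ is of Frobenius type, then on $(\sigma^m)^*V$ we
have $\theta(1\otimes x)=1\otimes q^m\theta x$. So $\zeta^\theta$ fixes
$1\otimes x$ when $\zeta^{q^m}=1$, and
\begin{equation} \label{eq:pull}
\Pi_m(f\otimes x)=\Pi_m(f)\otimes x \qquad (f\in\calE,\ x\in V).
\end{equation}

Suppose that $M$ is defined over $\Ed$, satisfies the Robba condition, and has
$\rho_M(0)=0$. For $x\in M$, the series defining $\Pi_mx$ converges for $w_0$ and
for all $w_r$ with $r$ small, and the limits agree coefficient by coefficient.
Hence $\Pi_mx\in M$, and we may compute it in either $M\otimes\calE$ or
$M\otimes\calR$.

We rely on two theorems, neither of which involves a Frobenius structure. The
first is due to Kedlaya \cite[Theorem~22.1.4]{KedBook}; see also
\cite[\S1.5]{KedFam}.

\begin{theorem} \label{thm:turrittin}
Let $k$ be perfect, and let $M$ be a $\nabla$-module over $\calR$ with
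$\rho_M(r)\to0$ as $r\to0^+$. Then $M\otimes\calR_L$ satisfies the Robba
condition for some finite separable extension $L$ of $k((t))$.
\end{theorem}

The second is the existence of exponents together with the $p$-adic Fuchs
theorem. It is due to Christol and Mebkhout \cite{CM}, and we use the formulation
of Dwork \cite{Dw}; see \cite[Definition~13.5.2, Theorems~13.5.5, 13.5.6
and~13.6.1]{KedBook} and \cite[\S1.2]{KedFam}.

\begin{theorem} \label{thm:fuchs}
Let $M$ be a $\nabla$-module of rank $n$ over $\calR$ satisfying the Robba
condition. Fix a basis and a sufficiently small $r>0$. Then there is a tuple
$A\in\ZZ_p^n$, called an exponent of $M$, with the following properties.
\begin{enumerate}
\item[(a)] For each $m\geq1$ there are sections $u_{1,m},\dots,u_{n,m}$ of $M$ on
the annulus $r/2\leq v(t)\leq 3r/2$ such that
$\zeta^\theta u_{l,m}=\zeta^{A_l}u_{l,m}$ whenever $\zeta^{q^m}=1$, and whose
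coordinate matrix $U_m$ satisfies
\[
w_s(U_m)\geq-Cm,\qquad w_s(\det U_m)\leq Cm\qquad (r/2\leq s\leq 3r/2)
\]
for a constant $C$ independent of $m$.
\item[(b)] If all differences $A_i-A_j$ are rational, then $M$ has a basis on
which $\theta$ acts by a matrix over $K$ whose eigenvalues are congruent to
$A_1,\dots,A_n$ modulo $\ZZ$.
\end{enumerate}
\end{theorem}

We will also use the following elementary estimate several times.

\begin{lemma} \label{lem:tworadii}
Let $b,B\in\RR$ and $r>0$. If $g=\sum g_jt^j$ satisfies $w_s(g)\geq sb-B$ for
$s=r/2$ and $s=3r/2$, then $w_r(g_jt^j)\geq rb-B+\frac r2|j-b|$ for all $j$.
\end{lemma}
\begin{proof}
Use $s=r/2$ when $j\geq b$, and $s=3r/2$ when $j<b$.
\end{proof}

\section{Constructing test vectors}

In this section $k$ is perfect, so that $\sigma$ is bijective on $K$, and
$\sigma$ is standard. We work entirely over $\calE$; overconvergence plays no
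role. We first replace subquotients by quotients.

\begin{lemma} \label{lem:quot}
Every $\nabla$-module of Frobenius type is a quotient of a $\nabla$-module
admitting a Frobenius structure.
\end{lemma}
\begin{proof}
Let $N\cong\sigma^*N$, and let $\calC$ be the category of subquotients of finite
direct sums of copies of $N$. It is a $K$-linear abelian category with objects of
finite length and finite-dimensional $\Hom$ spaces. By a result of Gabber
\cite[Proposition~2.14]{Del}, such a category of subquotients has a projective
generator. So $\calC$ has finitely many indecomposable projectives up to
isomorphism, and if $P$ is their direct sum, every object is a quotient of a
power of $P$.

For $V\in\calC$, the operator $\Pi_1$ projects $\sigma^*V$ onto $1\otimes V$, by
(\ref{eq:pull}). Horizontal maps commute with $\Pi_1$, so
$\sigma^*:\calC\to\calC$ is fully faithful. By (\ref{eq:expand}), a
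$\nabla$-submodule of $\sigma^*V$ is spanned by its intersection with
$1\otimes V$, so it is the pullback of a $\nabla$-submodule of $V$. As
$N\cong\sigma^*N$, it follows that $\sigma^*$ is essentially surjective. It
therefore permutes the indecomposable projectives, and $\sigma^*P\cong P$.
\end{proof}

Let $\Et$ be the completion for $w_0$ of the direct limit of $\calE$ under
$\sigma$. Its elements are series in the $t^i$ with $i\in\ZZ[1/p]$; modulo any
power of $p$, the degrees which occur in such a series are bounded below and have
bounded denominators. Let $\tau:\Et\to\calE$ be the map which retains the terms
of integral degree. It is $\calE$-linear and does not decrease $w_0$.

Let $N$ be a $\nabla$-module over $\calE$ with a Frobenius structure, viewed as a
semilinear map $F$. Put $\Nt=N\otimes\Et$. Then $F$ is bijective on $\Nt$, and
$\tau$ induces a map $\Nt\to N$. Applying (\ref{eq:pull}) to the elements
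$fF^m(x)$ with $f\in\Et$ and $x\in N$, we find that
\begin{equation} \label{eq:psi}
\Pi_m\tau=F^m\tau F^{-m}\quad\text{on }\Nt.
\end{equation}
The field $\Et$ is complete and discretely valued, and $\sigma$ is bijective on
it. So $\Nt$ is the direct sum of its isoclinic parts $\Nt_s$
\cite[Chapter~14]{KedBook}. Replacing $\sigma$, $F$ and $q$ by powers, we assume
that the slopes $s$ are integers. Then $\Nt_s$ has a basis for which $p^{-s}F$ is
an isometry.

We say that a bounded sequence $(z_m)$ in a finite-dimensional vector space over
$\Et$ or $\calE$ has \emph{order at least $a$} if, for every $a'<a$, the parts of
degree less than $a'q^m$ of the coordinates of $z_m$ tend to $0$ for $w_0$. This
property is preserved by linear maps, because the entries of a matrix have degree
bounded below modulo each power of $p$. In particular it is independent of the
basis. It is also preserved by $\tau$. We say that $y\in\Nt_s$ has \emph{order at
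least $a$} if the sequence $(p^{-ms}F^my)$ does. In that case $F^{-1}(t^by)$ has
order at least $(a+b)/q$.

\begin{lemma} \label{lem:dense}
The elements having order at least $a$ for some $a\in\RR$ are dense in $\Nt_s$.
\end{lemma}
\begin{proof}
Put $\Phi=p^{-s}F$ and use a basis for which $\Phi$ is an isometry. For $z$ with
$w_0(z)\geq0$, let $d_j(z)$ be the least degree of a term in the coordinates of
$z$ which is nonzero modulo $p^j$, or $\infty$ if there is none. There is a
constant $c_j\geq0$ with $d_j(\Phi z)\geq qd_j(z)-c_j$, and so
\[
d_j(\Phi^lz)\geq q^l(d_j(z)-c_j)\qquad(l\geq0).
\]
Thus $o_j(z)=\liminf_l q^{-l}d_j(\Phi^lz)$ is greater than $-\infty$. It depends
only on $z$ modulo $p^j$.

Start with any $j\geq 1$ and any $y_j$ with $w_0(y_j)\geq0$, and choose
$a<o_j(y_j)$. For $m$ large we have $d_j(\Phi^my_j)-c_{j+1}>aq^m$. Delete from
$\Phi^my_j$ the terms of degree less than $d_j(\Phi^my_j)$, call the result $z$,
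and put $y_{j+1}=\Phi^{-m}z$. Then $y_{j+1}\equiv y_j\pmod{p^j}$, and
$o_{j+1}(y_{j+1})>a$ by the displayed inequality for $j+1$. Continuing with the
same $a$, we get a sequence converging to some $y\equiv y_j\pmod{p^j}$ with
$o_l(y)>a$ for all $l\geq j$. This $y$ has order at least $a$.
\end{proof}

We come to the main construction. The essential point is that $d-\sum a_i$ can be
made arbitrarily small in (b), while the normalization is the one that gives the
uniform bound in (a).

\begin{prop} \label{prop:test}
Let $W$ be a $\nabla$-module of Frobenius type of rank $n\geq1$, with a chosen
basis and a horizontal isomorphism $\omega:\wedge^nW\to\calE$. After replacing
$q$ by a power, there are integers $S$ and $h\geq1$ such that the forms
\[
D_m(x_1,\dots,x_n)=p^{mS}\,\omega(\Pi_mx_1,\dots,\Pi_mx_n)
\]
have the following properties.
\begin{enumerate}
\item[(a)] We have $w_0(D_m(x_1,\dots,x_n))\geq\sum_iw_0(x_i)-C$, with $C$
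independent of $m$ and of the $x_i\in W$.
\item[(b)] For every $\epsilon>0$ there exist $a_1,\dots,a_n\in\RR$ and $d\in\ZZ$
with $|d-\sum_ia_i|<\epsilon$, bounded sequences $(x_{1,m}),\dots,(x_{n,m})$ in
$W$, and a set $\Lambda$ of positive integers, such that:
\begin{enumerate}
\item[(i)] the coordinates of $x_{i,m}$ have only terms of degree at least
$a_iq^m$;
\item[(ii)] for $m\in\Lambda$, the valuation of the coefficient of $t^{dq^m}$ in
$D_m(x_{1,m},\dots,x_{n,m})$ is bounded above;
\item[(iii)] $\Lambda$ meets $\{m,\dots,m+h-1\}$ for all large $m$.
\end{enumerate}
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:quot}, $W$ is a quotient of some $N$ as above. Let $H$ be the
space of horizontal alternating $n$-linear forms on $N$. It is finite-dimensional
over $K$ and contains the pullback of $\omega$, which we again call $\omega$. Put
$h=\dim H$. The rule $(F\eta)(Fx_1,\dots,Fx_n)=\sigma(\eta(x_1,\dots,x_n))$
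defines a semilinear bijection of $H$. Let $H=\bigoplus H_\mu$ be the slope
decomposition. As before, we may assume that each $\mu$ is an integer and that
$p^{-\mu}F$ is an isometry of $H_\mu$. Write $\omega=\sum\omega_\mu$, and let
$H'_\mu$ be the span of the $F^{-m}\omega_\mu$ for $m\geq0$.

For $\eta\in H$ and $y_i\in\Nt$, put
$\langle\eta;y_1,\dots,y_n\rangle=\eta(\tau y_1,\dots,\tau y_n)\in\calE$. This is
a bounded $K$-multilinear pairing. By (\ref{eq:psi}),
\begin{equation} \label{eq:pairing}
\eta(\Pi_m\tau y_1,\dots,\Pi_m\tau y_n)
=\sigma^m\langle F^{-m}\eta;F^{-m}y_1,\dots,F^{-m}y_n\rangle.
\end{equation}
Let $S$ be the largest value of $\mu+s_1+\dots+s_n$ for which the pairing is not
identically zero on $H'_\mu\times\Nt_{s_1}\times\dots\times\Nt_{s_n}$; there is
such a value because $\omega\neq0$.

To prove (a), lift the $x_i$ to $N$ by a fixed linear section, and decompose the
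lifts and $\omega$ by slopes in (\ref{eq:pairing}). The terms with
$\mu+\sum s_i>S$ vanish. Each of the others has $w_0$ at least
$-mS+\sum w_0(x_i)-C$.

For (b), define a \emph{datum} to consist of a form $\eta\in H'_\mu$, real
numbers $a_i$, elements $y_i\in\Nt_{s_i}$ of order at least $a_i$, and an integer
$d$, such that $\mu+\sum s_i=S$ and the coefficient of $t^d$ in
$\langle\eta;y_1,\dots,y_n\rangle$ is nonzero. Data exist by
Lemma~\ref{lem:dense}. Given one, (\ref{eq:expand}) and (\ref{eq:pairing}) yield
\[
\langle\eta;y_1,\dots,y_n\rangle=\sum_{0\leq b_1,\dots,b_n<q}t^{-\sum b_i}\,
\sigma\langle F^{-1}\eta;F^{-1}(t^{b_1}y_1),\dots,F^{-1}(t^{b_n}y_n)\rangle.
\]
Some summand has a nonzero coefficient of $t^d$. That summand provides a new
datum, with
\[
a_i'=\frac{a_i+b_i}{q},\qquad d'=\frac{d+\sum b_i}{q},\qquad
d'-\sum a_i'=\frac{d-\sum a_i}{q}.
\]
Repeating this step, we reach a datum with $|d-\sum a_i|<\epsilon$. Fix it.

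Let $x_{i,m}$ be the image in $W$ of $\tau(p^{-ms_i}F^my_i)$. The sequence
$(x_{i,m})_m$ is bounded and has order at least $a_i$. By (\ref{eq:pairing}),
\[
D_m(x_{1,m},\dots,x_{n,m})
=\sum_{\mu'}\sigma^m\langle p^{m\mu}F^{-m}\omega_{\mu'};y_1,\dots,y_n\rangle.
\]
The terms with $\mu'>\mu$ vanish by the choice of $S$, and those with $\mu'<\mu$
tend to $0$. To treat the remaining term, put $\Psi=p^\mu F^{-1}$, a bijective
semilinear isometry of $H'_\mu$. The elements $\Psi^j\omega_\mu$ with
$0\leq j<h$ span $H'_\mu$. Expressing the bounded sequence $\Psi^{-m}\eta$ in
terms of them, we see that $\eta$ is a combination of
$\Psi^m\omega_\mu,\dots,\Psi^{m+h-1}\omega_\mu$ with coefficients bounded
independently of $m$. The coefficient of $t^d$ in
$\langle\,\cdot\,;y_1,\dots,y_n\rangle$ is a $K$-linear form which is nonzero at
$\eta$. So on at least one of these $h$ elements, its valuation is at most a
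constant independent of $m$. This gives a set $\Lambda$ satisfying (ii) and
(iii).

Finally, decrease each $a_i$ slightly, keeping $|d-\sum a_i|<\epsilon$, and
delete the terms of degree less than $a_iq^m$ from the coordinates of $x_{i,m}$.
Then (i) holds. The deleted parts tend to $0$, so by (a), property (ii) persists
once finitely many elements are removed from $\Lambda$.
\end{proof}

\section{Locating the exponents} \label{sec:exp}

In this section and the next we make the following assumptions: $k$ is perfect;
$\sigma$ is standard; $M$ is a $\nabla$-module of rank $n\geq1$ over $\Ed$
satisfying the Robba condition; $W=M\otimes\calE$ is of Frobenius type; and there
is a horizontal isomorphism $\omega:\wedge^nM\to\Ed$. We always apply
Proposition~\ref{prop:test} with a basis of $M$. The vectors $x_{i,m}$ then lie
in $M$, by property (i).

For $B\in\ZZ_p$, let $\alpha_m(B)\in\RR/\ZZ$ be the class of $B_m/q^m$, where
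$B_m$ is any integer congruent to $B$ modulo $q^m$. The map $\alpha_m$ is
additive, and $q\alpha_{m+1}=\alpha_m$. Write $\|\cdot\|$ for the distance to the
nearest integer.

\begin{lemma} \label{lem:key}
Suppose that $A\in\ZZ_p^n$ has property (a) of Theorem~\ref{thm:fuchs} for
$M\otimes\calR$ and some sufficiently small $r>0$. Let $a_i,d,\Lambda$ be as in
Proposition~\ref{prop:test}(b). Then for $m\in\Lambda$,
\[
\min_\nu\sum_{i=1}^n\|a_i+\alpha_m(A_{\nu(i)})\|
\leq2\Big(d-\sum_{i=1}^na_i\Big)+O(mq^{-m}),
\]
where $\nu$ runs over the permutations of $\{1,\dots,n\}$.
\end{lemma}
\begin{proof}
We drop the index $m$ from $u_{l,m}$ and $x_{i,m}$. Put
$\delta=\omega(u_1,\dots,u_n)$ and $c=\sum A_l$. All terms of $\delta$ have
degree congruent to $c$ modulo $q^m$. We have $w_r(\delta)\leq O(m)$, and
$w_s(\delta)\geq-O(m)$ for $s=r/2$ and $s=3r/2$. By Lemma~\ref{lem:tworadii}, a
term of $\delta$ which achieves $w_r(\delta)$ has degree $O(m)$. Hence
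$\|\alpha_m(c)\|=O(mq^{-m})$.

Let $g_l(x)=\omega(u_1,\dots,x,\dots,u_n)$, with $x$ in the $l$-th place. Since
$\omega$ is horizontal, $g_l(\Pi_mx)$ consists of the terms of $g_l(x)$ whose
degree is congruent to $c-A_l$ modulo $q^m$. By property (i), we have
$w_s(g_l(x_i))\geq sa_iq^m-O(m)$ for $s=r/2$ and $s=3r/2$. So
Lemma~\ref{lem:tworadii} gives
\[
w_r(g_l(\Pi_mx_i))\geq q^m\Big(ra_i+\frac r2\|a_i+\alpha_m(A_l)\|\Big)-O(m).
\]
By Cramer's rule,
$\delta^{n-1}\omega(\Pi_mx_1,\dots,\Pi_mx_n)=\det(g_l(\Pi_mx_i))_{l,i}$.
Therefore
\[
w_r(D_m(x_1,\dots,x_n))\geq q^m\Big(r\sum_ia_i
+\frac r2\min_\nu\sum_i\|a_i+\alpha_m(A_{\nu(i)})\|\Big)-O(m).
\]
For $m\in\Lambda$, the left side is at most $rdq^m+O(1)$ by property (ii).
Dividing by $rq^m/2$ gives the claim.
\end{proof}

\begin{prop} \label{prop:rational}
The exponent $A$ of $M\otimes\calR$ given by Theorem~\ref{thm:fuchs} has rational
entries.
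\end{prop}
\begin{proof}
Let $h$ be as in Proposition~\ref{prop:test} and put $\kappa=h!\,n!$. Fix
$\epsilon>0$, and take the corresponding $a_i,d,\Lambda$. For $m$ large, choose
$m'<m''$ in $\Lambda$ with $m\leq m'<m+h$ and $l=m''-m'\leq h$. Put
$\beta_i=\alpha_{m''}(A_i)$, so that $q^l\beta_i=\alpha_{m'}(A_i)$. By
Lemma~\ref{lem:key}, each of the tuples $(\beta_i)$ and $(q^l\beta_i)$ is, up to
order, within $2\epsilon$ of $(-a_i)$ in every entry. So for some permutation
$\nu$,
\[
\|q^l\beta_i-\beta_{\nu(i)}\|\leq4\epsilon\qquad(i=1,\dots,n).
\]
Iterate this $\kappa/l$ times. Since $\nu^{\kappa/l}$ is the identity, we get
$\|(q^\kappa-1)\beta_i\|\leq4q^\kappa\epsilon$. Putting $B=(q^\kappa-1)A_i$, we
conclude that $\|\alpha_m(B)\|\leq4q^{\kappa+2h}\epsilon$ for all large $m$.

As $h$ and $\kappa$ do not depend on $\epsilon$, this shows that
$\alpha_m(B)\to0$. So we can choose integers $B_m\equiv B\pmod{q^m}$ with
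$B_m=o(q^m)$. For $m$ large, $B_{m+1}-B_m$ is a multiple of $q^m$ of absolute
value less than $q^m$, hence is zero. Thus $B\in\ZZ$, and $A_i$ is rational.
\end{proof}

\section{Descending horizontal sections}

We keep the assumptions of Section~\ref{sec:exp}. Let $\calR^+$ be the subring of
$\calR$ consisting of the series with no terms of negative degree. The following
lemma is a weak form of a factorization in \cite[\S6]{Ked04}.

\begin{lemma} \label{lem:factor}
For any invertible matrix $Y$ over $\calR$, there is an invertible matrix $V$
over $\Ed$ such that $YV$ has entries in $\calR^+$.
\end{lemma}
\begin{proof}
Fix a small $r>0$. Approximating $Y^{-1}$, we find a matrix $V_0$ over
$K[t,t^{-1}]$ with $YV_0=I+Z$ and $w_r(Z)>0$. Then $V_0$ is invertible over
$\Ed$. Let $(\cdot)_-$ denote the part of negative degree. The map
$X\mapsto-(Z+ZX)_-$ is a contraction for $w_r$. Its fixed point $X$ has only
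terms of negative degree and has $w_r(X)>0$. So $X$ has entries in $\Ed$ and
$w_0(X)>0$. Since $((I+Z)(I+X))_-=0$, we may take $V=V_0(I+X)$.
\end{proof}

\begin{prop} \label{prop:descend}
Suppose that $M\otimes\calR$ has a basis $f_1,\dots,f_n$ on which $\theta$ acts
by a nilpotent matrix over $K$. Then every horizontal linear form
$\lambda:W\to\calE$ carries $M$ into $\Ed$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:factor}, $M$ has a basis $e_1,\dots,e_n$ contained in
$\bigoplus\calR^+f_i$. We apply Proposition~\ref{prop:test} with this basis. Call
$x\in M$ \emph{positive} if its coordinates in terms of the $e_i$ have only terms
of positive degree; then $x\in\bigoplus t\calR^+f_i$. The operators
$\zeta^\theta$ fix the $f_i$, because $\log\zeta=0$. So
$\Pi_mx\in\bigoplus t^{q^m}\calR^+f_i$ for positive $x$. Also
$\omega(f_1,\dots,f_n)$ is killed by $\theta$, hence lies in $K$. Consequently,
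the value of $D_m$ on any $n$ positive vectors has only terms of degree at least
$nq^m$.

Take $\epsilon=1/4$ in Proposition~\ref{prop:test}(b). Lemma~\ref{lem:key}
applies with $A=0$ and $u_{l,m}=f_l$, and shows that $\sum\|a_i\|<1/2$. If $d_i$
is the integer nearest to $a_i$, it follows that $\sum d_i=d$. Multiplying
$x_{i,m}$ by $t^{(1-d_i)q^m}$, we may therefore assume that $a_i>1/2$ for all $i$
and that $d=n$. In particular the $x_{i,m}$ are positive.

Fix a positive vector $x$, and let $\ell$ be the constant term of $\lambda(x)$.
Put
\[
P_m=t^{-nq^m}D_m(x_{1,m},\dots,x_{n,m}),
\]
and define $P_{i,m}$ in the same way with $x$ in place of $x_{i,m}$. These series
have no terms of negative degree, and they are bounded uniformly in $m$ by
Proposition~\ref{prop:test}(a). Apply $\lambda$ to Cramer's rule for the vectors
$\Pi_mx$ and $\Pi_mx_{i,m}$. Since $\lambda$ commutes with $\Pi_m$, we get
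\[
P_m\,\Pi_m(\lambda(x))=\sum_{i=1}^nP_{i,m}\,\Pi_m(\lambda(x_{i,m})).
\]

We compare constant terms as $m\to\infty$. The terms of negative degree in
$\Pi_m(\lambda(x))$ are terms of $\lambda(x)$ of degree at most $-q^m$, so they
tend to $0$ uniformly. Hence the constant term on the left is
$P_m(0)\ell+o(1)$. The coordinates of $x_{i,m}$ are bounded and have only terms
of degree at least $q^m/2$, so the part of $\lambda(x_{i,m})$ of degree at most
$0$ tends to $0$. Hence the constant term on the right is $o(1)$. But
$v(P_m(0))$ is bounded above for $m\in\Lambda$, so $\ell=0$.

Taking $x=t^je_i$ for all $j\geq1$, we see that $\lambda(e_i)$ has no terms of
negative degree. In particular it lies in $\Ed$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (c) follows from (b) applied to $\Hom(\sigma^*M,M)$, whose base change to
$\calE$ is of Frobenius type. Since the hypothesis is stable under duality, in
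place of (b) we may prove:
\begin{enumerate}
\item[(b$'$)] every horizontal linear form on $M\otimes\calE$ carries $M$ into
$\Ed$.
\end{enumerate}
An element of $\calE$ which becomes overconvergent after an extension of $K$, or
after a finite separable extension of $k((t))$, already lies in $\Ed$. So (b$'$)
may be checked after such extensions. Replacing $K$ by the completion of its
direct limit under $\sigma$, we may assume that $k$ is perfect. We now prove (a)
and (b$'$) together, for $M$ of rank $n\geq1$.

By Lemma~\ref{lem:solv} and Lemma~\ref{lem:radius}(a), $\rho_M(r)\to0$ as
$r\to0^+$. By Theorem~\ref{thm:turrittin}, after a finite separable extension we
may assume that $M$ satisfies the Robba condition. The conclusions (a) and (b$'$)
do not involve $\sigma$, so by Lemma~\ref{lem:solv} we may then take $\sigma$ to
be standard.

Next we trivialize the determinant. For $a\in\ZZ_p$, let $\calE(a)$ be the
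$\nabla$-module with a generator $g$ satisfying $\theta g=ag$. By
Theorem~\ref{thm:fuchs} in rank one, $\wedge^nM\otimes\calR$ has such a
generator. It lies in $\wedge^nM$, because the units of $\calR$ lie in $\Ed$.
Thus $\calE(a)$ is a subquotient of some $N\cong\sigma^*N$, and so are all its
pullbacks $\calE(q^ja)$. As $N$ has finite length, two of these are isomorphic.
This means that $(q^j-q^i)a\in\ZZ$ for some $i\neq j$, so $a\in\QQ\cap\ZZ_p$.
After adjoining a root of $t$ of order prime to $p$, we may assume that
$\wedge^nM$ is trivial.

The assumptions of Section~\ref{sec:exp} now hold. By
Proposition~\ref{prop:rational} and Theorem~\ref{thm:fuchs}(b), $M\otimes\calR$
has a basis on which $\theta$ acts by a matrix over $K$ with eigenvalues in
$\QQ\cap\ZZ_p$. Adjoining a further root of $t$ of order prime to $p$ preserves
those assumptions and makes the eigenvalues integers. Multiplying the generalized
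eigenspaces by suitable powers of $t$, we make the matrix nilpotent. This proves
(a), and (b$'$) follows from Proposition~\ref{prop:descend}.
\end{proof}

The passage from the local statement to the global one follows the pattern of
\cite{KedFF}. It uses Theorem~\ref{thm:main}(b) over an imperfect residue field.

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Part (b) follows by applying (a) to the internal $\Hom$'s between $\calM$ and its
Frobenius pullback, in both directions.

For (a), recall that the functor $\calM\mapsto\widehat{\calM}$ is faithful, and
that morphisms of overconvergent isocrystals descend along proper surjections and
along Zariski coverings \cite{Laz}. So a horizontal section of $\widehat{\calM}$
is overconvergent if it becomes so on such a covering, the descent condition
holding by faithfulness. By de~Jong's theorem on alterations \cite{dJ96}, we may
assume that $X$ is smooth. A smooth variety is covered by open subsets which are
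finite \'etale over affine spaces \cite{KedEt}. Pushing forward, we may assume
that $X=\mathbb{A}^d_k$.

Now $\calM$ is a finite projective module with integrable connection over the
ring $K[x_1,\dots,x_d]^\dagger$ of overconvergent power series, and
$\widehat{\calM}$ is its base change to the Tate algebra
$K\langle x_1,\dots,x_d\rangle$. We use the Frobenius lift $x_i\mapsto x_i^q$.
Let $K'$ be the completion of $K(z_1,\dots,z_d)$ for the Gauss norm, with
$\sigma(z_i)=z_i^q$. Form $\calE$ and $\Ed$ over $K'$, with $\sigma$ standard.
The map
\[
\iota:K\langle x_1,\dots,x_d\rangle\to\calE,\qquad x_i\mapsto z_i/t,
\]
commutes with Frobenius and takes $-\sum x_i\,\partial/\partial x_i$ to $\theta$.
The coefficient of $t^{-j}$ in $\iota(f)$ is the homogeneous part of $f$ of
degree $j$, evaluated at $z$. So $\iota(f)\in\Ed$ if and only if $f$ is
overconvergent.

Put $M=\calM\otimes_\iota\Ed$. Finite modules with integrable connection over the
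Tate algebra are projective, so base change along $\iota$ preserves subquotients.
Hence $M\otimes\calE$ is of Frobenius type. By Theorem~\ref{thm:main}(b), every
horizontal section of $\widehat{\calM}$ maps into $M$. Writing $\calM$ as a
direct summand of a free module, we see that the coordinates of the section are
overconvergent, so that it lies in $\calM$.
\end{proof}

\section{Constructing a counterexample}

It remains to prove Theorem~\ref{thm:counter}. We take a limit of trivial
connections whose fundamental matrices diverge, although one of their columns
converges over $\calE$. The construction is modelled on the method of successive
conjugations of Anosov and Katok \cite{AK}.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Put $w_*=\min\{w_0,w_1\}$, so that $w_r\geq w_*$ for $0\leq r\leq1$. We define
matrices $Y_j$ of determinant $1$ over $\QQ_p[t,t^{-1}]$, and write
$c_j=-w_*(Y_j)=-w_*(Y_j^{-1})\geq0$. Start with $Y_0=I$ and $n_0=0$. For
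$j\geq1$, put
\[
b_j=c_{j-1}+j,\qquad n_j=n_{j-1}+b_j+4(c_0+\dots+c_{j-1})+1,\qquad
z_j=p^{b_j}t^{-p^{n_j}},
\]
\[
Y_j=Y_{j-1}\begin{pmatrix}1&-z_j^{-1}\\ z_j&0\end{pmatrix},\qquad
T_j=p^{n_j}\begin{pmatrix}1&-z_j^{-1}\\0&-1\end{pmatrix}.
\]
A direct computation shows that $G_j=\theta(Y_j)Y_j^{-1}$ satisfies
$G_j=G_{j-1}+Y_{j-1}T_jY_{j-1}^{-1}$. Since $w_*(T_j)=n_j-b_j$, we have
\begin{equation} \label{eq:small}
w_*(Y_i^{-1}(G_j-G_{j-1})Y_i)>n_{j-1}\qquad(0\leq i<j).
\end{equation}
In particular the $G_j$ converge for $w_*$ to a matrix $G$ over $\Ed$ of trace
zero. Let $M=(\Ed)^2$, with $\theta$ acting by $f\mapsto\theta f-Gf$.

The first columns of $Y_j$ and $Y_{j-1}$ differ by a vector with
$w_0\geq b_j-c_{j-1}=j$. So these columns converge to a nonzero horizontal
element of $M\otimes\calE$. As $G$ has trace zero, $M\otimes\calE$ is an
extension of $\calE$ by $\calE$.

On the basis given by the columns of $Y_{j-1}$, the matrix $G$ is replaced by
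$G^{(j)}=Y_{j-1}^{-1}(G-G_{j-1})Y_{j-1}$. By (\ref{eq:small}),
$w_*(G^{(j)}-T_j)>n_j$. Fix $r\in(0,1]$. Since $b_j<n_j$, we have
$w_r(z_j^{-1})=rp^{n_j}-b_j>0$ for large $j$, and then
\begin{equation} \label{eq:diag}
w_r\big(G^{(j)}-p^{n_j}\diag(1,-1)\big)>n_j.
\end{equation}
By Lemma~\ref{lem:radius}(b), $M$ satisfies the Robba condition.

We claim that there is no nonzero $f\in\calR^2$ with $\theta f=Gf+af$ and
$a\in\QQ$, even after a finite extension of $K$. Suppose there is, and fix a
small $r>0$. For $j$ large, write $g=Y_{j-1}^{-1}f=\sum g_it^i$, so that
$(\theta-a)g=G^{(j)}g$. Choose $i$ with $w_r(g_it^i)=w_r(g)$. Comparing the
coefficients of $t^i$ and using (\ref{eq:diag}), we find that $v(i-a)=n_j$. On
the other hand, $|w_s(g)-w_s(f)|\leq c_{j-1}$ for $s=r/2,r,3r/2$. So
Lemma~\ref{lem:tworadii} gives $|i|=O(1+c_{j-1})=O(n_j)$. If $l$ is the
denominator of $a$, then $l(i-a)$ is a nonzero integer of size $O(n_j)$ which is
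divisible by $p^{n_j}$. This is impossible for large $j$, which proves the claim.
The case $a=0$ shows that $M$ has no nonzero horizontal element.

Finally, suppose that $M$ becomes unipotent over $\calR_L$, where we may take $L$
to be Galois. The span of the horizontal elements of $M\otimes\calR_L$ descends
to a nonzero submodule of $M\otimes\calR$, which satisfies the Robba condition
and becomes trivial over $\calR_L$. By a theorem of Matsuda (see
\cite[Theorem~19.4.1]{KedBook} or \cite[\S1.4]{KedFam}), such a module becomes
trivial over a tamely ramified extension. So after a finite extension of $K$,
there is a nonzero horizontal element of $M\otimes\calR[t^{1/l}]$ for some $l$.
Writing it as $\sum_{b=0}^{l-1}t^{-b/l}f_b$ with $f_b\in\calR^2$, we get
$\theta f_b=Gf_b+(b/l)f_b$ for each $b$. This contradicts the claim.
\end{proof}

\end{document}
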